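# Snowflake embeddings of thin Loewner carpets in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $1<Q<Q'<2$, Cheeger and Eriksson-Bique constructed infinitely many quasisymmetrically distinct $Q$-Loewner carpets with $(Q/Q')$-snowflake embeddings in the plane. We show that *every* $Q$-Loewner carpet has such an embedding for *every* $Q'\in(Q,2)$, and that no other exponent is possible. We also prove their conjecture that uncountably many of their examples are quasisymmetrically distinct.

The embedding result follows from a sharp planar form of Assouad's theorem. For $0<\alpha<1$, a compact metric space has an $\alpha$-snowflake embedding in $\mathbb R^2$ if and only if it has a power quasisymmetric embedding in $\mathbb R^2$ and its Assouad dimension is less than $2\alpha$. As a consequence, the conformal Assouad dimension of a planar continuum can be computed using only quasiconformal maps of the plane.

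## 1. Introduction

This paper concerns the ways in which a thin Loewner carpet can be placed in the plane. A metric space is *$Q$-Loewner* if it is Ahlfors $Q$-regular and supports a $(1,Q)$-Poincaré inequality. Cheeger and Eriksson-Bique [CE] proved that a compact planar $Q$-Loewner space with $1<Q<2$ is homeomorphic to the Sierpiński carpet and embeds quasisymmetrically in $S^2$. Such spaces are called *thin Loewner carpets*.

The main existence theorem of [CE] gives much better embeddings for particular carpets. For each $1<Q<Q'<2$, substitution rules adapted to $(Q,Q')$ produce $Q$-Loewner carpets which satisfy a $(1,1)$-Poincaré inequality and have $(Q/Q')$-snowflake embeddings in $\mathbb R^2$. Infinitely many of these are shown to be quasisymmetrically distinct, and it is conjectured that uncountably many are.

Here we show that the snowflake embeddings require no special structure, and we prove the conjecture. We first recall the definitions and earlier work, and then state the results.

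### 1.1. Quasisymmetries and snowflakes

A map $f\colon X\to\mathbb R^2$ is an *$\alpha$-snowflake embedding* if $|f(x)-f(y)|\asymp d(x,y)^\alpha$. For $\sigma>1$, the space $(X,d)$ is a *$\sigma$-snowflake* if $d^\sigma$ is comparable to a metric. It is then also a $\sigma'$-snowflake for $1<\sigma'<\sigma$.

An embedding $f$ is *power quasisymmetric* if for some $p\ge1$,
$$t^{p}\lesssim \frac{d(f(x),f(y))}{d(f(x),f(z))}\lesssim t^{1/p}\qquad\text{whenever } 0<t=\frac{d(x,y)}{d(x,z)}\le 1 .$$
This class is closed under composition and inversion. It contains all quasisymmetric embeddings of connected spaces and, quantitatively, all quasiconformal maps of $\mathbb R^2$; see [He, Chapters 10, 11].

The *Assouad dimension* $\dim_AX$ is the infimum of those $s$ for which every $r$-separated subset of a ball of radius $R\ge r$ has $\lesssim (R/r)^s$ points. It equals $Q$ if $X$ is $Q$-regular.

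### 1.2. Earlier embedding results

By Assouad's theorem [As], every doubling space has an $\alpha$-snowflake embedding in some $\mathbb R^n$. Naor and Neiman [NN] showed that $n$ can be taken independent of $\alpha\in(1/2,1)$. These results do not give the optimal target dimension. David [Da] obtains a sharp dimension, but for maps which need not be injective.

For the plane, the closest results known to us are the examples of [CE] and a theorem of Herron and Meyer [HM]. The latter says that a metric quasicircle is bi-Lipschitz to a planar quasicircle if and only if its Assouad dimension is less than $2$. Tyson and Wu [TW] lowered the dimension of certain self-similar sets, including the Sierpiński gasket, to $1+\varepsilon$ by quasiconformal maps of the ambient space.

In the other direction, Laakso [La] and Bishop [Bi] constructed quasisymmetric deformations of the Euclidean metric which no planar quasiconformal map realizes. The survey [DPT] discusses these examples.

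### 1.3. Thin Loewner carpets

**Theorem 1.1.** *Let $1<Q<2$.*

1) *A compact planar $Q$-Loewner space $X$ has an $\alpha$-snowflake embedding in $\mathbb R^2$ if and only if $Q/2<\alpha<1$. In particular, for every $Q'\in(Q,2)$ it has a $(Q/Q')$-snowflake embedding, whose image is Ahlfors $Q'$-regular.*

2) *For every $Q'\in(Q,2)$, the carpets constructed in [CE] for the pair $(Q,Q')$ fall into continuum many quasisymmetry classes.*

There are only continuum many compact metric spaces up to isometry, so both parts are optimal. Unlike the embeddings in [CE], those in part 1) are not explicit.

### 1.4. A sharp Assouad theorem in the plane

Part 1) is a case of the following characterization.

**Theorem 1.2.** *Let $X$ be a compact metric space and $0<\alpha<1$. Then $X$ has an $\alpha$-snowflake embedding in $\mathbb R^2$ if and only if $X$ has a power quasisymmetric embedding in $\mathbb R^2$ and $\dim_AX<2\alpha$.*

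The snowflake embedding is obtained from the given one by composing with a quasiconformal map of the whole plane.

**Theorem 1.3.** *Let $E\subset\mathbb R^2$ be compact, and let $d$ be a metric on $E$ such that the identity $(E,|\cdot|)\to(E,d)$ is power quasisymmetric. Suppose that $\dim_A(E,d)<2$ and that $(E,d)$ is a $\sigma$-snowflake for some $\sigma>1$. Then there is a quasiconformal map $F\colon\mathbb R^2\to\mathbb R^2$ with*
$$|F(x)-F(y)|\asymp d(x,y)\qquad (x,y\in E).$$

Thin Loewner carpets show that the snowflake hypothesis cannot be omitted.

The *conformal Assouad dimension* of a space is the infimum of the Assouad dimensions of its quasisymmetric images; see [Ty] for a survey.

**Corollary 1.4.** *The conformal Assouad dimension of a continuum $E\subset\mathbb R^2$ equals $\inf_F\dim_AF(E)$, taken over quasiconformal maps $F$ of $\mathbb R^2$. If $E$ is quasisymmetric to a $Q$-regular space and $Q<Q'<2$, then $F(E)$ is $Q'$-regular for some such $F$.*

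This applies in particular to the standard Sierpiński carpet.

### 1.5. Overview of the remainder of the paper

Section 2 encodes a metric by a function of location and scale.

Sections 3 and 4 show how to reset the derivative of a map near a thin set. We first make the derivative very small and then stretch it to the required size, following the pattern of the Nash–Kuiper theorem [Na]. The stretching combines a random perturbation with the width functions of Alberti, Csörnyei and Preiss [ACP]. As in [NN], the random choices are made with the local lemma. The contraction uses discrete harmonic functions, in the spirit of Tutte [Tu].

Section 5 iterates this procedure to realize every sufficiently slow deformation of the metric. The permitted rate depends on the dimension and the snowflake exponent, but not on the associated constants.

Section 6 joins the Euclidean metric to $d$ by finitely many slow deformations, and proves the embedding results. Section 7 proves part 2) of Theorem 1.1 and is independent of Sections 2–6.

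### 1.6. Notation and conventions

We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$. The open $r$-neighborhood of $E$ is $N_r(E)$. Coordinates in the plane are $z=(z_1,z_2)$, and $e\otimes q$ is the linear map $v\mapsto(q\cdot v)e$. Compact sets are assumed to have at least two points.

A compact set $E\subset\mathbb R^2$ is *$\gamma$-thin* if the counting bound in the definition of $\dim_A$ holds with $s=2-\gamma$. In that case
$$\operatorname{area}\big(N_r(E)\cap B(z,R)\big)\lesssim (r/R)^\gamma R^2\qquad(r\le R).$$
The constants in the thinness and snowflake conditions are invariant under rescaling.

## 2. Scale functions

In this section we replace functions of pairs of points by functions of a point and a radius.

**Definition 2.1.** Let $E\subset\mathbb R^2$ be compact and $\beta'\le\beta$. A positive function $\omega$ on pairs of distinct points of $E$ has *type $(\beta',\beta)$* if $\omega(x,y)\asymp\omega(y,x)$ and
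$$(s/r)^{\beta}\lesssim\frac{\omega(x,y)}{\omega(x,z)}\lesssim (s/r)^{\beta'}\qquad\text{whenever } s=|x-y|\le r=|x-z|.$$

**Lemma 2.2.** *If $\omega$ has type $(\beta',\beta)$, there is a function $m\colon\mathbb R^2\times(0,\infty)\to(0,\infty)$ with $m(x,|x-y|)\asymp\omega(x,y)$ on $E$, such that for $s\le r$ and all $x,y\in\mathbb R^2$,*
$$\Big(\frac sr\Big)^{\beta}\le\frac{m(x,s)}{m(x,r)}\le\Big(\frac sr\Big)^{\beta'},\qquad \Big|\log\frac{m(x,r)}{m(y,r)}\Big|\le(\beta-\beta')\frac{|x-y|}r. \tag{2.3}$$

*Proof.* For distinct $y,z\in E$, put $t=|y-z|$ and $R=\max(r,t,|x-y|)$. Define
$$m(x,r)=\sup_{y,z}\ \omega(y,z)\,(R/t)^{\beta'}(r/R)^{\beta}.$$
Each function in the supremum satisfies (2.3). Hence so does $m$, provided it is finite at one point.

Let $x,x'\in E$ and $r=|x-x'|>0$. Taking $(y,z)=(x,x')$ gives $m(x,r)\ge\omega(x,x')$. For an arbitrary pair $(y,z)$, choose $u\in\{x,x'\}$ and $v\in\{y,z\}$ as far apart as possible. Then $R/2\le|u-v|\le3R$, so
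$$\omega(y,z)\lesssim(t/R)^{\beta'}\omega(u,v),\qquad \omega(u,v)\lesssim(R/r)^\beta\omega(x,x').$$
Thus $m(x,r)\lesssim\omega(x,x')$. ∎

We call $m$ a *scale function* for $\omega$.

**Lemma 2.4.** *Let $d$ be a metric on $E$ of type $(1/p,p)$, with scale function $m$.*

1) *Let $s>\dim_A(E,d)$, $x\in E$ and $r'\le r$. For every $r'$-separated set $Y\subset E\cap B(x,2r)$,*
$$\sum_{y\in Y}m(y,r')^s\lesssim m(x,r)^s. \tag{2.5}$$

2) *If $\dim_A(E,d)<2$, then $\dim_A(E,|\cdot|)<2$.*

*Proof.* 1) For distinct $y,y'\in Y$ we have $d(y,y')\gtrsim m(y,r')$. Also $d(x,y)+m(y,r')\lesssim m(x,r)$. Fix $s_0$ between $\dim_A(E,d)$ and $s$. There are $\lesssim2^{is_0}$ points of $Y$ with $m(y,r')\asymp2^{-i}m(x,r)$. Summing over $i$ gives (2.5).

2) Take $s\in(1,2)$ in 1). Suppose a square of side $r$ is divided into $n^2$ equal subsquares, $n\ge5$, all of which meet $E$. Choose a point of $E$ in every second subsquare of every second row. Call this set $Y$, and fix $x\in Y$.

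By the triangle inequality for $d$, the sum of $m(y,r/n)$ along each chosen row is $\gtrsim m(x,r)$. Hölder's inequality and (2.5) then give
$$n\,m(x,r)\lesssim\sum_{y\in Y}m(y,r/n)\lesssim n^{2-2/s}m(x,r).$$
Since $s<2$, this bounds $n$. So for some fixed $n$, every square has a subsquare which misses $E$. Iterating gives $\dim_AE\le\log(n^2-1)/\log n<2$. ∎

## 3. Stretching a map near a thin set

In this section we show that a map whose derivative is too small near a thin set can be corrected, with a small loss of conformality.

In Sections 3 and 4 we fix $\gamma\in(0,1]$, a $\gamma$-thin set $E$, and a positive function $a$ on $\mathbb R^2$ such that $\log a$ is $1$-Lipschitz. The parameter $K$ is large.

An *exponent* is a number $\ge1$ which depends only on $\gamma$ and on previously chosen exponents. Implicit constants, and the required size of $K$, may also depend on the thinness and snowflake constants of $E$. They do not otherwise depend on $E$, on $a$, or on the maps involved.

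**Definition 3.1.** A map $F$ is *$P$-regular relative to $a$* on a set if, on that set, it is smooth, $\det DF>0$, the singular values of $DF$ lie in $[a/P,aP]$, and $\|D^2F\|\le aP$. When $a\equiv1$ we simply say *$P$-regular*.

A *move of size $r$* is a homeomorphism of $\mathbb R^2$ which displaces points by at most $r$, is the identity off $N_r(E)$, and is bi-Lipschitz with a constant depending only on $K$ and the constants above.

### 3.1. Perturbing a thin set away from flat curves

We use two standard probabilistic facts.

- *McDiarmid's inequality* [Mc]. If $X$ is a function of independent variables, and changing the $i$th changes $X$ by at most $c_i$, then $\mathbb P(X\ge\mathbb EX+t)\le\exp(-2t^2/\sum c_i^2)$.
- *The Lovász local lemma* [AS]. Suppose each of finitely many events has probability at most $\pi$ and is mutually independent of all but $D\geq1$ of the others. If $4\pi D\le1$, then with positive probability none of them occurs.

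**Lemma 3.2.** *Let $0<\kappa\le1/4$. For all sufficiently small $\varepsilon$ there is a diffeomorphism $g$ of $\mathbb R^2$, equal to the identity off $N_{5\sqrt\varepsilon}(E)$, with*
$$|g-\mathrm{id}|\le\sqrt\varepsilon,\qquad\|Dg-I\|\le\kappa,\qquad\|D^2g\|\lesssim\varepsilon^{-1/2},$$
*such that every unit segment meets $N_{10\varepsilon}(g(E))$ in length at most $\varepsilon^{\gamma/10}$.*

*Proof.* Put $\nu=\sqrt\varepsilon$. Fix a smooth bump function $\chi$ which equals $1$ on $B(0,1)$ and is supported in $B(0,2)$. For $v\in\nu\mathbb Z^2\cap N_{3\nu}(E)$, let $\xi_v$ be independent and uniform in the unit disc. Set
$$h(z)=z+c_0\kappa\nu\sum_v\xi_v\,\chi\big((z-v)/\nu\big).$$
Here the absolute constant $c_0$ is chosen so that $\|Dh-I\|\le\kappa/2$ and $|h-\mathrm{id}|\le\nu/2$. Then $g=h^{-1}$ satisfies the displayed bounds.

If $z\notin N_{2\nu}(E)$, then $h(z)\notin N_{30\varepsilon}(E)$. Otherwise some bump equals $1$ at $z$. Conditioned on the other variables, $h(z)$ is then uniform in a disc of radius $c_0\kappa\nu$. By thinness, in both cases
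$$\mathbb P\big(h(z)\in N_{30\varepsilon}(E)\big)\lesssim\varepsilon^{\gamma/2},$$
with a constant depending on $\kappa$.

Let $L$ be a segment of length at most $2$ with endpoints in $\varepsilon\mathbb Z^2$. Let $X_L$ be the length of $\{z\in L:h(z)\in N_{30\varepsilon}(E)\}$. It depends on $\lesssim1/\nu$ variables, and each can change it by at most $4\nu$. By McDiarmid's inequality, the event $X_L\ge\mathbb EX_L+\varepsilon^{1/8}$ has probability at most $\exp(-c\varepsilon^{-1/4})$.

Only finitely many of these events can occur, and each is mutually independent of all but $\lesssim\varepsilon^{-4}$ others. By the local lemma, we can choose the $\xi_v$ so that $X_L\lesssim\varepsilon^{\gamma/2}+\varepsilon^{1/8}$ for all $L$.

Every unit segment corresponds affinely to some $L$, with displacement at most $\varepsilon$. Since $h$ is $2$-Lipschitz, the segment meets $N_{10\varepsilon}(g(E))$ in length at most $2X_L\le\varepsilon^{\gamma/10}$. ∎

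Applying this at $n$ consecutive scales raises the gain to the $n$th power, while the distortion stays bounded.

**Lemma 3.3.** *Let $n\in\mathbb N$, let $1/\varepsilon$ be a sufficiently large integer, and let $\ell>0$. Put $\lambda=\varepsilon^n\ell$ and $\tau=\varepsilon^{n\gamma/10}$. There is a diffeomorphism $G$, equal to the identity off $N_\ell(E)$, with*
$$|G-\mathrm{id}|\le\ell,\qquad\|DG-I\|\le1/2,\qquad\|D^2G\|\lesssim1/\lambda,$$
*which has the following property. For each unit vector $e$ there is a smooth function $w_e\colon\mathbb R^2\to[0,\ell]$ with*
$$|\nabla w_e|\lesssim\frac1\varepsilon,\qquad\|D^2w_e\|\lesssim\frac1{\varepsilon\lambda},\qquad-\tau\le\partial_ew_e\le2,$$
*and $\partial_ew_e\ge1/2$ on $G(N_\lambda(E))$.*

*Proof.* **Step 1. The map $G$.** Put $\ell_j=\varepsilon^j\ell$ and $E_0=E$. For $0\le j<n$, apply Lemma 3.2 to $E_j$, with $\kappa=1/(4n)$ and unit of length $\ell_j$. Call the resulting map $g_j$, and put $E_{j+1}=g_j(E_j)$.

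All partial compositions of the $g_j$ have derivative within $1/2$ of $I$, so the sets $E_j$ are uniformly thin. The map $G=g_{n-1}\circ\dots\circ g_0$ satisfies the stated bounds. Every point of $G(E)$ is within $\ell_{j+1}$ of $E_{j+1}$.

**Step 2. Flat curves spend little time near $G(E)$.** Rotate the coordinates so that $e=(1,0)$, and put $U=N_{3\lambda}(G(E))$. We claim that for every $\varepsilon$-Lipschitz function $\phi$ on an interval $I$ of length $\ell$,
$$\int_I1_U(t,\phi(t))\,dt\le\tau\ell. \tag{3.4}$$

Subdivide $I$ successively into intervals of lengths $\ell_1,\dots,\ell_n$. Call an interval *hit* if the graph over it meets $U$. Over an interval of length $\ell_j$, the graph stays within $\ell_{j+1}$ of a horizontal segment. The part of this segment over a hit subinterval of length $\ell_{j+1}$ lies in $N_{10\ell_{j+1}}(E_{j+1})$. So the proportion of subintervals which are hit is at most $\varepsilon^{\gamma/10}$. Multiplying over $j$ gives (3.4).

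**Step 3. The width function.** Following [ACP], define
$$w(z)=\sup\Big\{\int_s^{z_1}\big(1_U(t,\phi(t))-\tau\big)\,dt-\frac{|\phi(z_1)-z_2|}{\varepsilon}\Big\}.$$
The supremum is over $s\le z_1$ and $\varepsilon$-Lipschitz functions $\phi$. By (3.4), $0\le w\le\ell$. Clearly $w$ is $(1/\varepsilon)$-Lipschitz in $z_2$.

For $h>0$, restricting a competitor for $z+he$ shows that $w(z+he)\le w(z)+2h$. Conversely, extend a competitor for $z$ by moving toward height $z_2$ with slope $\varepsilon$, and horizontally once that height is reached. This gives $w(z+he)\ge w(z)-\tau h$. If $[z,z+he]\subset U$, it gives $w(z+he)\ge w(z)+(1-\tau)h$.

Since $G(N_\lambda(E))\subset N_{3\lambda/2}(G(E))$, we obtain $w_e$ by mollifying $w$ at radius $\lambda$. ∎

### 3.2. Stretching in one direction

**Proposition 3.5.** *For every exponent $b$ there is an exponent $c$ with the following property. Let $F$ be $K^b$-regular relative to $a$ on $N_{K^{-b}}(E)$. On this set, let $e$ be a locally $K^b$-Lipschitz field of unit vectors, defined up to sign, with $|DF\,e|\le a$.*

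*Then there is a move $\Psi$ of size $1/16$ such that, on $N_{K^{-c}}(E)$, the map $F'=F\circ\Psi$ is $K^c$-regular relative to $a$ and*
$$a\lesssim\|DF'\|\lesssim\|DF\|+aK^{1/5},\qquad\det DF'\asymp\frac{a}{|DF\,e|}\det DF. \tag{3.6}$$

*Proof.* Apply Lemma 3.3 with
$$\varepsilon=1/\lceil K^{1/5}\rceil,\qquad n=\lceil100b/\gamma\rceil,\qquad\ell=\theta^2,\quad\text{where }\theta=K^{-20b}.$$
Then $\tau\le K^{-2b}$. The function $k=a/|DF\,e|$ takes values in $[1,K^b]$. It is constant up to a factor $2$ on each disc of radius $5\theta$ centered in $E$.

Let $\{x_i\}$ be a maximal $\theta$-separated subset of $E$. Choose smooth functions $\chi_i\ge0$, supported in $B(x_i,2\theta)$, with $\|D^j\chi_i\|\lesssim\theta^{-j}$ for $j\le2$. Arrange that $\sum\chi_i\le1$, with equality on $N_{\theta/2}(E)$. Put $k_i=k(x_i)$, choose $e_i=\pm e(x_i)$, and define
$$H(z)=z+\sum_i\chi_i(z)(k_i-1)\,w_{e_i}(z)\,e_i,\qquad\Psi=H\circ G.$$

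Let $z\in N_{2\theta}(E)$ and $|x-z|\le\theta$, and write $e=e(x)$, $k=k(x)$. For the indices $i$ which contribute at $z$, there are signs $\varsigma_i$ with $|\varsigma_ie_i-e|\lesssim K^b\theta$. Put
$$q=\sum_i\chi_i(z)(k_i-1)\varsigma_i\nabla w_{e_i}(z).$$
Then $|q|\lesssim k/\varepsilon\lesssim K^{2b}$. Since $K^b(K^b\theta/\varepsilon+\ell/\theta)\lesssim K^{-17b}$, we have
$$DH(z)=I+e\otimes q+O(K^{-17b}),\qquad q\cdot e=\sum_i\chi_i(k_i-1)\,\partial_{e_i}w_{e_i}+O(K^{-17b}). \tag{3.7}$$

In particular $q\cdot e\ge-1/2$, so $\det DH=1+q\cdot e+O(K^{-15b})\ge1/4$. Thus $H$ is a local diffeomorphism which is the identity off a compact set, and hence is a diffeomorphism. It satisfies $\|DH^{\pm1}\|\lesssim K^{2b}$ and $|H-\mathrm{id}|\lesssim K^b\ell$. So $\Psi$ is a move of size $3\theta$.

Now let $x\in N_\lambda(E)$, $z=G(x)$ and $A=DF(x)$. By (3.7) and Lemma 3.3, $1+q\cdot e\asymp k$. Also $DF(\Psi(x))=A+O(aK^{2b}\ell)$. Therefore
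$$DF'(x)=\big(M+O(aK^{-16b})\big)DG(x),\qquad M=A(I+e\otimes q).$$
The matrix $M$ satisfies
$$\|M\|\lesssim\|A\|+a/\varepsilon\lesssim aK^b,\qquad|Me|\asymp a,\qquad\det M\asymp k\det A\gtrsim a^2K^{-2b}.$$
The error term is negligible in all three estimates, and (3.6) follows.

Finally, $1/\lambda$ and the first two derivatives of $G$ and $H$ are bounded by a power of $K$ which depends only on $b$ and $\gamma$. Together with (3.6), this gives the regularity of $F'$. ∎

### 3.3. Stretching in both directions

**Proposition 3.8.** *For every exponent $b$ there is an exponent $c$ with the following property. Suppose that on $N_{K^{-b}}(E)$ the map $F$ is $K^b$-regular relative to $a$ and $\|DF\|\le aK^{-1/4}$.*

*Then there is a move $\Psi$ of size $1/8$ such that, on $N_{K^{-c}}(E)$, the map $F\circ\Psi$ is $K^c$-regular relative to $a$ and its derivative has singular values in $[aK^{-1/4},aK^{1/4}]$.*

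*Proof.* Apply Proposition 3.5 with $e=(1,0)$. Let $s_1\ge s_2$ be the singular values of $DF'$. Since $\det DF\le|DF\,e|\,\|DF\|$, (3.6) gives
$$a\lesssim s_1\lesssim aK^{1/5},\qquad s_2\lesssim\|DF\|\le aK^{-1/4}.$$
The eigenvalues of $(DF')^TDF'$ therefore differ by $\gtrsim a^2$. So the direction $e'$ with $|DF'e'|=s_2$ is well defined up to sign. It is locally Lipschitz, with constant at most $K$ to some exponent.

Apply Proposition 3.5 again, to $F'$ and $e'$. The resulting derivative has norm $\lesssim aK^{1/5}$ and determinant $\asymp as_1\gtrsim a^2$. Its smaller singular value is thus $\gtrsim aK^{-1/5}$. ∎

## 4. Contracting a map near a snowflake

In this section we prove the following complement to Proposition 3.8.

**Proposition 4.1.** *There is an exponent $c$ with the following property. If the $\gamma$-thin set $E$ is also a $(1+\gamma)$-snowflake, then there is a move $\Psi$ of size $1/8$ which is $K^c$-regular on $N_{K^{-c}}(E)$ and satisfies $\|D\Psi\|\le K^{-2}$ there.*

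We will push $E$ close to a square grid and contract it along each edge.

### 4.1. A single edge

Let $R=[\frac15,\frac45]\times[-\frac15,\frac15]$.

**Lemma 4.2.** *Let $Z\subset[0,1]\times[-\frac1{10},\frac1{10}]$ be a compact $(1+\gamma)$-snowflake, and let $1/(20\lambda)$ be a sufficiently large integer. There is a diffeomorphism $\Theta=(u,v)$ of $R$ such that:*

1) *$\Theta$ is the identity on $\partial R$ and near the vertical sides of $R$;*

2) *$\Theta$ is $\lambda^{-c}$-regular on $R$, for an absolute constant $c$;*

3) *$|\nabla u|\lesssim\lambda^\gamma$ at each point of $N_\lambda(Z)\cap R$ where $u\in[\frac25,\frac35]$.*

*Proof.* **Step 1. A lattice function without extrema.** Consider the lattice $\{(i\lambda,j\lambda):i+j\text{ even}\}$, with edges joining diagonal neighbors. Its cells are tilted squares. Let $\Omega$ be the set of vertices in $(\frac3{10},\frac7{10})\times(-\frac3{20},\frac3{20})$.

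Call a function on the vertices *admissible* if it equals $z_1$ off $\Omega$. Call an edge *marked* if it has an endpoint in $\Omega$ and both endpoints lie in $N_{10\lambda}(Z)$. Write $\Delta_e$ for the difference of a function across an edge $e$.

Let $\varrho$ be a metric on $Z$ comparable to $|\cdot|^{1+\gamma}$. Put
$$\phi=\tfrac3{10}+\tfrac25\min\big(1,\ C\varrho(\cdot,Z\cap\{z_1\le\tfrac25\})\big),$$
where the distance to the empty set is infinite. Choose $C$ so that $\phi=\frac7{10}$ on $Z\cap\{z_1\ge\frac35\}$. At each vertex of $\Omega\cap N_{10\lambda}(Z)$, let $f$ be the value of $\phi$ at a nearest point of $Z$. Put $f=z_1$ at all other vertices.

A marked edge can leave $\Omega$ only at $z_1=\frac3{10}$ or $z_1=\frac7{10}$, and then $\Delta_ef=0$. Hence $|\Delta_ef|\le\kappa$ on all marked edges, where $\kappa\asymp\lambda^{1+\gamma}$.

Among admissible functions $u$, minimize
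$$\sum_{e\text{ meets }\Omega}(\Delta_eu)^2+\sum_{e\text{ marked}}(\Delta_eu/\kappa)^{2n}.$$
By comparison with $f$, the minimum is bounded independently of $n$. So for large $n$ the minimizer has $|\Delta_e|\le2\kappa$ on marked edges. Its Euler–Lagrange equation says that it is harmonic on $\Omega$ for certain positive edge conductances.

For the admissible harmonic function, each $\Delta_e$ is a rational function of the conductances. None of these vanishes identically, since equal conductances give the function $z_1$. After a small perturbation of the conductances, we obtain an admissible harmonic $u_0$ with $\Delta_eu_0\ne0$ on every edge and $|\Delta_eu_0|\le3\kappa$ on marked edges.

By harmonicity, each vertex of $\Omega$ has a higher and a lower neighbor. Following monotone paths out of $\Omega$ shows that $\frac3{10}<u_0<\frac7{10}$ on $\Omega$. It follows that each vertex outside $\Omega$ also has a higher neighbor, on its right, and a lower one, on its left.

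Let $S$ be an increasing homeomorphism of $\mathbb R$ which fixes $\lambda\mathbb Z$ pointwise and spaces evenly the values of $u_0$ in each complementary interval. Put
$$u_1=(1-\lambda^\gamma)u_0+\lambda^\gamma S\circ u_0.$$
This function is admissible and orders the vertices as $u_0$ does. Since $\#\Omega+1\le\lambda^{-2}$, we have
$$\lambda^4\le|\Delta_eu_1|\le1\ \text{ on all edges},\qquad|\Delta_eu_1|\lesssim\lambda^{1+\gamma}\ \text{ on marked edges}. \tag{4.3}$$

**Step 2. A smooth function without critical points.** For every $t$, the vertices with $u_1>t$ span a connected subgraph. Indeed, an increasing path from any of them continues indefinitely, so it enters the half-plane $z_1>\max(t,1)$. Similarly, the vertices with $u_1<t$ span a connected subgraph.

By the Jordan curve theorem, this excludes two configurations:

- a vertex whose four neighbors are alternately higher and lower;
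- a cell with two opposite corners both higher than the other two.

In either case, a path joining the two higher vertices closes up, through the vertex or across the cell, to a curve separating the two lower ones.

Consequently $u_1$ is monotone through each vertex along one of the two lattice lines. Likewise, each cell has two opposite edges along which $u_1$ increases in the same direction.

Use coordinates in which the cells are unit squares, and extend $u_1$ bilinearly to each cell. In these coordinates, on every disc of radius $\lambda^4/10$, one partial derivative has constant sign and modulus at least $\lambda^4/2$. There are three cases:

- If the disc lies in a cell, differentiate along the two opposite edges just found.
- If it meets one lattice line, differentiate along that line.
- If it meets two, differentiate along the monotone line through their common vertex.

In the last two cases we use that the mixed derivative is at most $2$ in each cell.

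Let $u$ be the convolution of this extension with a radial bump of radius $\lambda^4/10$. Return to the original coordinates. Then $|\nabla u|\ge\lambda^4$, and $u=z_1$ near $\partial R$. The derivatives of $u$ up to order three are *polynomially bounded*, by which we mean bounded by an absolute power of $1/\lambda$.

To check 3), let $z\in N_\lambda(Z)$ and $u(z)\in[\frac25,\frac35]$. Every edge with both endpoints in $N_{10\lambda}(Z)$ has $|\Delta_eu_1|\le\lambda$. So the vertices within $4\lambda$ of $z$ have values $u(z)+O(\lambda)$, and therefore belong to $\Omega$. The edges between them are marked, and (4.3) gives $|\nabla u(z)|\lesssim\lambda^\gamma$.

**Step 3. The second coordinate.** Since $u$ has no critical points, $u(R)=[\frac15,\frac45]$ and $u$ has no closed level curves. Each level set $\{u=t\}\cap R$ is therefore a single arc from $(t,-\frac15)$ to $(t,\frac15)$.

These arcs have polynomially bounded length. Indeed, in any disc of radius a small multiple of $\min|\nabla u|/\max\|D^2u\|$, a level set lies on a single $1$-Lipschitz graph.

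Put $X=(-\partial_2u,\partial_1u)$ and $Y=\nabla u/|\nabla u|^2$. Let $T(z)$ be the time taken by the flow of $X$ to reach $z$ from the bottom of $R$. Let $L(t)=T(t,\frac15)$. Both $L$ and $1/L$ are polynomially bounded. Define
$$v=-\frac15+\frac25\,\frac{T}{L(u)}.$$
Then $\Theta=(u,v)$ is a diffeomorphism of $R$ which satisfies 1). Its Jacobian is $2/(5L(u))$.

It remains to bound two derivatives of $T$; those of $L$ follow by restriction. Since $Xu=0$ and $Yu=1$, we have $[X,Y]=\psi X$ for a function $\psi$. Both $\psi$ and $Y\psi$ are polynomially bounded. From $XT=1$ we get
$$X(YT)=\psi,\qquad X(YYT)=\psi^2+Y\psi.$$
Near the bottom of $R$ we have $YT=YYT=0$. Integrating along the flow of $X$ bounds $YT$ and $YYT$ polynomially. The remaining second derivatives in the frame $X,Y$ are $XYT=\psi$ and $XXT=YXT=0$. This proves 2). ∎

### 4.2. Proof of Proposition 4.1

After rescaling, it suffices to find a move of size $10$. We compose three maps.

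**Step 1. Pushing $E$ toward the grid.** By thinness, the central half of each square of the unit grid contains a disc of fixed radius which misses $E$. Its position in the square can be taken from a fixed finite list.

In each square meeting $E$, expand this disc to cover the concentric square of side $\frac45$, by a diffeomorphism which is the identity near the boundary. Only finitely many models are needed. The resulting diffeomorphism $g$ is therefore $C$-regular for a constant $C$. The set $E'=g(E)$ is a $(1+\gamma)$-snowflake, and it lies within $\frac1{10}$ of the grid lines.

**Step 2. The edges.** Place a copy of $R$ along each grid edge, rotated if the edge is vertical. These rectangles have disjoint interiors. Choose $\lambda\asymp K^{-3/\gamma}$.

In each rectangle within distance $1$ of $E'$, apply Lemma 4.2 to the part of $E'$ within $\frac1{20}$ of that rectangle. Extend by the identity to a bi-Lipschitz map $\Theta$ of the plane. The set $N_\lambda(E')$ avoids the sides of the rectangles parallel to their grid edges. Hence $\Theta$ is $\lambda^{-c}$-regular on $N_\lambda(E')$.

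**Step 3. The collapse.** Let $h\colon\mathbb R\to\mathbb R$ be smooth, with $h(t+1)=h(t)+1$, $h=0$ on $[-\frac25,\frac25]$, and $0\le h'\le10$. Put $h_s=(1-s)\,\mathrm{id}+sh$ for $0\le s\le s_0=1-\lambda^{c+1}$.

The isotopy $h_s\times h_s$ has speed at most $1$. Multiply its velocity field by a smooth cutoff with bounded gradient, equal to $1$ on $N_4(E')$ and supported in $N_5(E')$. Integrate up to time $s_0$. The resulting diffeomorphism $\Phi$ equals $h_{s_0}\times h_{s_0}$ on $N_3(E')$. By Gronwall's inequality, its bi-Lipschitz constant is bounded in terms of $\lambda$.

We estimate $D(\Phi\circ\Theta)$ on $N_\lambda(E')$. Outside the rectangles, both coordinates are within $\frac15$ of integers, so this derivative is $\lambda^{c+1}I$. In a horizontal rectangle, its rows are $h_{s_0}'(u)\nabla u$ and $\lambda^{c+1}\nabla v$. Here $h'_{s_0}(u)=\lambda^{c+1}$ unless $u\in[\frac25,\frac35]$ modulo $1$, in which case $|\nabla u|\lesssim\lambda^\gamma$. Vertical rectangles are treated in the same way.

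Thus $\Psi=\Phi\circ\Theta\circ g$ satisfies $\|D\Psi\|\lesssim\lambda^\gamma\lesssim K^{-3}$ on $N_{\lambda/C}(E)$. It is a move of size $10$, and the regularity of the three factors gives that of $\Psi$. ∎

## 5. Slow deformations are realized by quasiconformal maps

In this section we apply Propositions 3.8 and 4.1 at a geometric sequence of scales. Each step discards the error of the previous one, so the errors do not accumulate.

**Theorem 5.1.** *For every $\gamma\in(0,1]$ there is $\delta_0(\gamma)>0$ with the following property. Let $E$ be $\gamma$-thin, let $0<\delta\le\delta_0$, and let $\omega$ have type $(-\delta,\delta)$. Assume that either*

(i) *$E$ is a $(1+\gamma)$-snowflake, or*

(ii) *$\omega(x,y)=|x-y|^{-\delta}$.*

*Then there is a quasiconformal map $F$ of $\mathbb R^2$ with $|F(x)-F(y)|\asymp|x-y|\,\omega(x,y)$ on $E$.*

*Proof.* **Step 1. One scale.** There is an exponent $c$ such that the following holds for large $K$.

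> (∗) Let $F$ be $K$-regular relative to $a$ on $N_1(E)$. Assume (i), or that $\|DF\|\le aK^{-1/4}$ on $N_1(E)$. Then there is a move $\Psi$ of size $1/4$ such that, on $N_{K^{-c}}(E)$, the map $F\circ\Psi$ is $K^c$-regular relative to $a$ and its derivative has singular values in $[aK^{-1/4},aK^{1/4}]$.

Under the second assumption this is Proposition 3.8. Under the first, precompose $F$ with the move of Proposition 4.1. The norm of the derivative becomes $\lesssim a/K$, and Proposition 3.8 applies.

Fix such a $K$. It works for all rescalings of $E$. Put $\delta_0=1/(2c+2)$, which depends only on $\gamma$.

**Step 2. The iteration.** We may assume $\operatorname{diam}E\le1$. Let $m$ be a scale function for $\omega$; in case (ii) take $m(x,r)=r^{-\delta}$. Normalize it so that $m(x_0,1)=1$ for some $x_0\in E$. Put
$$\lambda=K^{-1/(2\delta)}\le K^{-c-1},\qquad r_k=\lambda^k,\qquad a_k=m(\cdot,r_k).$$
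By (2.3), $\log a_k$ is $(1/r_k)$-Lipschitz and $K^{-1/2}\le a_{k+1}/a_k\le K^{1/2}$. In case (ii), $a_{k+1}=K^{1/2}a_k$.

We construct bi-Lipschitz maps $F_k$ which are smooth and orientation preserving on $N_{r_k}(E)$ and satisfy there:

- the singular values of $DF_k$ lie in $[a_k/K,a_kK]$, and $\|D^2F_k\|\le Ka_k/r_k$;
- in case (ii), $\|DF_k\|\le a_kK^{-1/4}$.

Start with $F_0=K^{-1/2}\mathrm{id}$. Given $F_k$, apply (∗) to the map $z\mapsto F_k(r_kz)/r_k$, the set $E/r_k$ and the function $z\mapsto a_k(r_kz)$. Scaling back gives a move $\Psi_k$ of size $r_k/4$. It is $L$-bi-Lipschitz, with $L$ independent of $k$.

Put $F_{k+1}=F_k\circ\Psi_k$. On $N_{r_{k+1}}(E)$ its singular values are within a factor $K^{1/4}$ of $a_k$, and
$$\|D^2F_{k+1}\|\le K^ca_k/r_k\le a_{k+1}/r_{k+1}.$$
The bounds on $a_{k+1}/a_k$ now give the required properties of $F_{k+1}$.

**Step 3. The limit.** Off $N_{r_k/4}(E)$ we have $F_{k+1}=F_k$. The map $\Psi_k$ preserves this neighborhood, and $F_k$ has dilatation at most $K^2$ on it. By induction, every $F_k$ is $K^2L^2$-quasiconformal. All the $F_k$ agree off $N_1(E)$, so a subsequence converges locally uniformly to a quasiconformal map $F$.

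Let $x,y\in E$ with $r_{k+1}<|x-y|\le r_k$, and let $l>k$. The homeomorphism $\Psi_k\circ\dots\circ\Psi_{l-1}$ displaces points by at most $r_k/3$. Hence
$$F_k\big(B(x,r_k/6)\big)\subset F_l\big(B(x,r_k/2)\big)\subset F_k\big(B(x,r_k)\big).$$
From now on constants may depend on $K$ and $\lambda$. The set on the left has area $\gtrsim(a_k(x)r_k)^2$, and the set on the right has diameter $\lesssim a_k(x)r_k$. Since the $F_l$ are uniformly quasisymmetric,
$$|F_l(x)-F_l(y)|\asymp\operatorname{diam}F_l\big(B(x,r_k/2)\big)\asymp a_k(x)r_k\asymp|x-y|\,\omega(x,y).$$
The constants do not depend on $l$, so the estimate passes to $F$. ∎

## 6. Joining two metrics by slow deformations

In this section we prove the embedding results. The obvious interpolation $|x-y|^{1-t}d(x,y)^t$ is unsuitable, because a geometric mean of metrics need not be comparable to a metric. Instead we alternate between the two metrics on long blocks of scales. Defining metrics by products of weights over scales is a familiar device; compare [KL, CP].

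### 6.1. The intermediate scale functions

Let $E$ and $d$ be as in Theorem 1.3. By Lemma 2.4, $E$ is thin for some positive parameter. Apply case (ii) of Theorem 5.1 with a small $\delta$. The image of $E$ is a $1/(1-\delta)$-snowflake, and its Assouad dimension is still less than $2$.

Replace $E$ by this image, transport $d$, and rescale so that $\operatorname{diam}E\le1$. We may now fix $s<2$ and $\sigma>1$ such that both $(E,|\cdot|)$ and $(E,d)$ are $\sigma$-snowflakes of Assouad dimension less than $s$.

Choose $s'\in(s,2)$ and $\sigma'\in(1,\sigma)$, and put $\gamma=\min(2-s',\sigma'-1,1)$. Let $d$ have type $(1/p,p)$ and scale function $m$. Fix an integer $J\ge p^2/\delta_0(\gamma)$. Let $\rho\le1/3$ be small, to be chosen below, and put $r_k=\rho^k$.

For $0\le j\le J$, define $m_j$ on $\mathbb R^2\times(0,1]$ by $m_j(x,1)=1$ and, for $r_{k+1}\le r\le r_k$,
$$\frac{m_j(x,r)}{m_j(x,r_k)}=\begin{cases}m(x,r)/m(x,r_k)&\text{if }(k\bmod J)<j,\\ r/r_k&\text{otherwise.}\end{cases}$$
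In the first case we say that block $k$ *uses* $d$ and $m$. In the second, it uses the Euclidean metric and the scale function $r$.

Then $m_0(x,r)=r$, and $m_J(x,r)\asymp m(x,r)$ for $x\in E$. Each $m_j$ satisfies the first estimate in (2.3) with $(\beta',\beta)=(1/p,p)$. Summing a geometric series shows that $\log m_j(\cdot,r)$ is $(6p/r)$-Lipschitz. These bounds do not depend on $\rho$.

**Lemma 6.1.** *If $\rho$ is small enough, the following holds for every $j$. Suppose $F\colon E\to\mathbb R^2$ satisfies $|F(x)-F(y)|\asymp m_j(x,|x-y|)$. Then $F(E)$ is $\gamma$-thin and is a $(1+\gamma)$-snowflake.*

*Proof.* Let $Y_k$ be a maximal $r_k$-separated subset of $E$. The constants in (6.2) and (6.3) below are independent of $\rho$. Once $\rho$ has been fixed, later constants may depend on it.

**Step 1. Thinness.** Assign to each point of $Y_{k+1}$ a parent in $Y_k$ within distance $r_k$. Let $x\in Y_k$, and apply (2.5) to the metric used by block $k$. For each child $y$ of $x$, the ratio $m_j(y,r_{k+1})/m_j(x,r_k)$ is $\lesssim\rho^{1/p}$. Therefore
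$$\sum_{y\text{ child of }x}\Big(\frac{m_j(y,r_{k+1})}{m_j(x,r_k)}\Big)^{s'}\lesssim\rho^{(s'-s)/p}. \tag{6.2}$$
For small $\rho$ this sum is at most $1/2$. The sum of $m_j(y,r_l)^{s'}$ over all $l\ge k$ and all descendants $y\in Y_l$ of $x$ is then at most $2m_j(x,r_k)^{s'}$.

Let $B$ be a ball in $F(E)$ with center $F(x)$ and radius $R\le\operatorname{diam}F(E)$, and let $t<R$. Choose $k$ with $m_j(x,r_k)\asymp R$ and $F^{-1}(B)\subset\overline B(x,r_k)$.

For each $z\in F^{-1}(B)$, choose $l\ge k$ with $m_j(z,r_l)\asymp t$, and $y\in Y_l$ within $r_l$ of $z$. Then $m_j(y,r_l)\asymp t$ and $|F(z)-F(y)|\lesssim t$. Moreover, $y$ descends from one of the boundedly many points of $Y_k\cap\overline B(x,4r_k)$. So only $\lesssim(R/t)^{s'}$ pairs $(y,l)$ occur. This proves that $F(E)$ is $\gamma$-thin.

**Step 2. Smoothing across one block.** Put $W_k(x)=m_j(x,r_k)^{\sigma'}$. Call $f\colon E\to\mathbb R$ *$k$-tame* if $|f(u)-f(v)|\le W_k(u)$ whenever $|u-v|\le3r_k$.

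Let block $k$ use the metric $d^*$ and scale function $m^*$. Let $\varrho$ be a metric comparable to $(d^*)^\sigma$. For $y\in Y_k$, define on $E$
$$\phi_y=\min\Big(1,\ \frac{\varrho(\cdot,E\setminus B(y,2r_k))}{m^*(y,r_k)^\sigma}\Big),\qquad\chi_y=\frac{\phi_y}{\sum_{y'}\phi_{y'}}.$$
Then $\phi_y\gtrsim1$ on $\overline B(y,r_k)$, and $\phi_y=0$ off $B(y,2r_k)$. These balls have bounded overlap.

If $f$ is $k$-tame, put $f'=\sum_yf(y)\chi_y$. Then $|f'-f|\le W_k$. For $|u-v|\le3r_{k+1}$,
$$\begin{aligned}|f'(u)-f'(v)|&\le\sum_y|f(y)-f(u)|\,|\chi_y(u)-\chi_y(v)|\\&\lesssim W_k(u)\Big(\frac{m^*(u,r_{k+1})}{m^*(u,r_k)}\Big)^\sigma\le\rho^{(\sigma-\sigma')/p}\,W_{k+1}(u).\end{aligned} \tag{6.3}$$
So for small $\rho$, the function $f'$ is $(k+1)$-tame. We may also assume that $W_{k+1}\le W_k/2$.

**Step 3. The snowflake property.** Given distinct $x,x'\in E$, choose $k$ minimal with $10r_k\le|x-x'|$. For a small constant $c_0$, the function $f_k=c_0W_k(x)1_{B(x,5r_k)}$ is $k$-tame. Step 2 produces $l$-tame functions $f_l$ for $l\ge k$. They converge to a function $f$ with $|f-f_l|\le2W_l$.

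Each $f_l(u)$ is an average of values of $f_k$ on $B(u,4r_k)$. Hence $0\le f\le c_0W_k(x)=f(x)$, and $f=0$ off $B(x,9r_k)$. In particular $f(x')=0$.

We claim that $|f(u)-f(v)|\lesssim|F(u)-F(v)|^{\sigma'}$ for all $u,v\in E$. If $r_{l+1}<|u-v|\le r_l$ with $l\ge k$, the left side is $\lesssim W_l(u)$, which suffices. If $|u-v|>r_k$, the left side vanishes unless one of the two points lies in $B(x,9r_k)$. In that case the right side is $\gtrsim W_k(x)$.

Summing along any chain $x=x_0,\dots,x_n=x'$ in $E$ gives
$$|F(x)-F(x')|^{\sigma'}\lesssim f(x)-f(x')\lesssim\sum_i|F(x_i)-F(x_{i-1})|^{\sigma'}.$$
The infimum of these sums over all chains is therefore a metric on $F(E)$ comparable to $|\cdot|^{\sigma'}$. Since $\sigma'\ge1+\gamma$, the lemma follows. ∎

### 6.2. Proof of Theorem 1.3

We show by induction on $j$ that some quasiconformal map $F_j$ satisfies
$$|F_j(x)-F_j(y)|\asymp m_j(x,|x-y|)\qquad(x,y\in E).$$
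Take $F_0=\mathrm{id}$. Given $F_j$ with $j<J$, define a function on pairs of points of $F_j(E)$ by
$$\omega\big(F_j(x),F_j(y)\big)=\frac{m_{j+1}(x,|x-y|)}{m_j(x,|x-y|)}.$$
It is symmetric up to a constant factor.

As a function of $\log r$, the quantity $\log(m_{j+1}/m_j)(x,r)$ is $p$-Lipschitz. It is constant on every block with $k\not\equiv j\pmod J$. So between two radii $r'\le r$ it changes by at most
$$\frac pJ\log\frac r{r'}+C\ \le\ \frac{p^2}J\log\frac{m_j(x,r)}{m_j(x,r')}+C.$$
Thus $\omega$ has type $(-\delta,\delta)$ on $F_j(E)$, with $\delta=p^2/J\le\delta_0(\gamma)$.

By Lemma 6.1, case (i) of Theorem 5.1 applies to $F_j(E)$ and $\omega$. Composing the resulting map with $F_j$ gives $F_{j+1}$. The map $F_J$ proves the theorem. ∎

### 6.3. Proofs of the consequences

*Proof of Theorem 1.2.* Suppose that $f$ is a power quasisymmetric embedding and $\dim_AX<2\alpha$. Transport the metric $d^\alpha$ to $E=f(X)$. It is a $(1/\alpha)$-snowflake metric of Assouad dimension $\dim_AX/\alpha<2$, so Theorem 1.3 applies.

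Conversely, an $\alpha$-snowflake embedding $f$ is power quasisymmetric, and $\dim_AX=\alpha\dim_Af(X)\le2\alpha<2$. By Lemma 2.4, $\dim_Af(X)<2$. Hence $\dim_AX<2\alpha$. ∎

*Proof of Theorem 1.1, part 1).* By [CE, Section 2], $X$ is a carpet and has a quasisymmetric embedding in $S^2$. The image omits a point, so stereographic projection gives a quasisymmetric embedding in $\mathbb R^2$. Since $X$ is connected, this embedding is power quasisymmetric. As $\dim_AX=Q$, Theorem 1.2 settles the range $0<\alpha<1$.

For $\alpha>1$, an $\alpha$-Hölder map is constant on rectifiable curves, and $X$ contains nonconstant ones. For $\alpha=1$, Cheeger's differentiation theorem [Ch] excludes a bi-Lipschitz embedding, as noted in [CE, §1.7]. ∎

*Proof of Corollary 1.4.* One inequality is immediate, and there is nothing more to prove if the conformal Assouad dimension is $2$. Otherwise, let $d$ be any metric on $E$ which is quasisymmetric to the Euclidean one and has $\dim_A(E,d)<2$. For $\dim_A(E,d)/2<\alpha<1$, Theorem 1.3 realizes $d^\alpha$ by a quasiconformal map. Let $\alpha\to1$ for the first assertion, and take $\alpha=Q/Q'$ for the second. ∎

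## 7. Continuum many quasisymmetrically distinct carpets

In this section we prove part 2) of Theorem 1.1. We use the invariant introduced in [CE]. The new point is a way to encode an arbitrary set of integers in it.

### 7.1. The examples and their invariant

Fix $1<Q<Q'<2$. We use the following two results.

**The examples** [CE, Sections 3–5]. There are three substitution rules, indexed by $i=0,1,2$, and frequencies $\theta_i\ge0$ with sum $1$. Rule $i$ subdivides each edge into $n_i\ge2$ parts and takes $k_i$ copies, where $k_0=k_2=1<k_1$. The numbers $\xi_i=\log(n_ik_i)-Q\log n_i$ satisfy $\sum_i\theta_i\xi_i=0$.

Call $\mathbf a\in\{0,1,2\}^{\mathbb N}$ *balanced* if $\#\{l\le k:a_l=i\}-\theta_ik$ is bounded for each $i$. A balanced sequence yields a $Q$-regular carpet $X_{\mathbf a}$ with a $(1,1)$-Poincaré inequality and an explicit $(Q/Q')$-snowflake embedding. Its measure satisfies $\mu(B(x,r))\asymp h_{\mathbf a}(r)$ for $r\le1$, where
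$$h_{\mathbf a}(r)=\prod_{l\le k}(n_{a_l}k_{a_l})^{-1}\quad\text{for }s_{k+1}<r\le s_k,\qquad s_k=\prod_{l\le k}n_{a_l}^{-1}.$$
The constant in this comparison, the doubling constant of $h_{\mathbf a}$, and the Poincaré constants are independent of $\mathbf a$.

**The invariant** [CE, Section 7]. If $X_{\mathbf a}$ and $X_{\mathbf a'}$ are quasisymmetrically equivalent, then for every $t\in(0,1]$,
$$\liminf_{r\to0}\frac{h_{\mathbf a}(tr)}{h_{\mathbf a}(r)}\asymp\liminf_{r\to0}\frac{h_{\mathbf a'}(tr)}{h_{\mathbf a'}(r)}.$$
The constant depends only on the constants just listed, and not on the Ahlfors regularity constants.

### 7.2. Proof of Theorem 1.1, part 2)

Since $Q>1$, we have $\xi_0,\xi_2<0$. Hence $\theta_1>0$ and $\xi_1>0$. Put $t_k=\log(1/s_k)$, and define
$$D_{\mathbf a}(t)=\sum_{l\le k}\xi_{a_l}\quad(t_k\le t<t_{k+1}),\qquad I_{\mathbf a}(T)=\limsup_{t\to\infty}\big(D_{\mathbf a}(t+T)-D_{\mathbf a}(t)\big).$$
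Then $-\log h_{\mathbf a}(e^{-t})=Qt+D_{\mathbf a}(t)+O(1)$. So there is a constant $C_0$, independent of the sequences, such that quasisymmetric equivalence implies
$$|I_{\mathbf a}(T)-I_{\mathbf a'}(T)|\le C_0\qquad\text{for all }T\ge0. \tag{7.1}$$

Fix a balanced sequence $\mathbf b$, so that $D_{\mathbf b}=O(1)$. Let $M$ be a large integer and put $H=\theta_1\xi_1M$. All $O(1)$ terms below are independent of $M$.

Take a block of $M$ consecutive terms of $\mathbf b$. Moving all its $1$'s to the front produces a *peak*: the function $D$ rises from $O(1)$ to $H+O(1)$ and falls back to $O(1)$. Moving them to the back produces a *trough*, with minimum $-H+O(1)$. Neither operation changes $t_k$ or $D$ outside the block.

In the variable $t$, each block has length at most $M\max_i\log n_i$. The summit of a peak occurs $\theta_1M\log n_1+O(1)$ after the start of its block. Since $t_{k+1}-t_k=O(1)$, a summit can be placed within $O(1)$ of any sufficiently large prescribed position. Put $T_0=10M\max_i\log n_i$.

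Let $S\subset\{1,2,\dots\}$ be nonempty. Form $\mathbf a_S$ from $\mathbf b$ by creating infinitely many pairs, each consisting of a trough followed by a peak, subject to the following conditions.

1) In each pair, the summit occurs $nT_0+O(1)$ after the minimum, for some $n\in S$.

2) Each $n\in S$ is used infinitely often.

3) The gaps between consecutive pairs tend to infinity.

The modifications take place in disjoint blocks of length $M$, so $\mathbf a_S$ is balanced.

If $n\in S$, then 1) and 2) give $I_{\mathbf a_S}(nT_0)\ge2H-O(1)$.

Suppose $n\notin S$ and $t$ is large. Then it cannot happen that $t$ lies in a trough and $t+nT_0$ lies in a peak. By 3) the two blocks would belong to the same pair, and this is excluded by 1) and the choice of $T_0$. Hence $I_{\mathbf a_S}(nT_0)\le H+O(1)$.

Choose $M$ so large that these two bounds differ by more than $C_0$. By (7.1), distinct sets $S$ give quasisymmetrically distinct carpets $X_{\mathbf a_S}$. ∎
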